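# The Lusztig–Vogan bijection for the classical groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G$ be a connected complex reductive group with set of dominant weights $\Lambda^+$. For nilpotent $e\in\mathfrak g$, choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ and let $Z_e$ be its centralizer. Let $\Omega(G)$ be the set of conjugacy classes of pairs $\omega=(e,V)$, with $V$ an irreducible representation of $Z_e$. Lusztig and Vogan conjectured, and Bezrukavnikov [B1] constructed, a canonical bijection
$$\gamma:\Omega(G)\to\Lambda^+ .$$
The construction gives no formula for $\gamma$.

**Previous results.** I cite the literature from memory.

- In type A, $\gamma$ was computed by Achar [A], and more simply by Rush [R]. Xi and Kim–Pylyavskyy describe it through the affine symmetric group.
- In other types there are results for special families, mainly local systems (McGovern, Chmutova–Ostrik, Achar–Sommers, Wong [W]).
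- The linear-algebra algorithm of Adams–Vogan computes $\gamma$ for a fixed group up to a chosen bound on the weight.
- Rush raises the extension to the other classical groups. His thesis conjectures an algorithm for even orbits in type C.

To my knowledge, no rule covering all pairs was known in any of the types B, C, D.

**New results.** Theorem A (§2) gives an explicit rule for $\gamma$ and $\gamma^{-1}$ for $Sp_N$, $SO_N$ and $Spin_N$. It covers every $N$, every orbit and every representation. By [B2], it also determines the two-sided cell of each shortest $(W,W)$-double coset representative in the corresponding extended affine Weyl groups.

The second theorem holds in all types.

**Theorem B.** *Let $L\subset G$ be a standard Levi subgroup. Let $\mathfrak u$ be the sum of the positive root spaces outside $\mathfrak l$, and $2\rho_{\mathfrak u}$ the sum of its roots. Suppose $\lambda\in\Lambda^+$ satisfies $\langle\lambda-2\rho_{\mathfrak u},\alpha^\vee\rangle>0$ for all simple roots $\alpha$ outside $L$.*

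*If $\gamma_L^{-1}(\lambda)=(e,V_L)$, then $\gamma_G^{-1}(\lambda)=(e,V)$, where $V$ is the unique irreducible $Z_e$-module whose $(\mathfrak u\cap\mathfrak z_e)$-invariants contain the $(Z_e\cap L)$-module $V_L\otimes\det(\mathfrak u^e)^{-1}$.*

For semisimple $G$, this reduces all weights outside an explicit finite box to proper Levi subgroups. Together with type A, the two theorems therefore leave only finitely many values to be found, all in the five exceptional groups. I do not tabulate those values.

**Method.** We turn Bezrukavnikov's sheaves into interpolation polynomials with leading exponent $\gamma(\omega)$. Removing a longest Jordan block gives a lower bound for this exponent. The bound is an injective function of $\omega$, which forces it to be exact.

The graded K-theory setting is Ostrik's [O], and row removal goes back to Kraft–Procesi. One insertion step resembles the particle motion of Bressoud and Warnaar for the Andrews–Gordon identities.

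## 2. The rule

Let $U=\mathbb C^N$ and $n=\lfloor N/2\rfloor$. We treat three cases together.

- **(C)** $G=Sp(U)$.
- **(O)** $G=O(U)$, with $\Omega(G)$ defined as above.
- **(S)** $G=Spin(U)$, using only *genuine* pairs, those not descending to $SO(U)$. For $N\le1$, take $G=\{\pm1\}$.

Put $\delta=0$ in (C), and $\delta=1$ otherwise. Call an integer $k$ *good* if $k\equiv\delta\pmod 2$, and *bad* otherwise. Let $\bar k$ be the largest good integer $\le k$.

### 2.1 Shapes

Let $I=\{1,2,\dots\}$ in (C) and (O), and $I=\{\frac12,\frac32,\dots\}$ in (S). Put $p_0=\min I$. A *shape* is a weakly decreasing $n$-tuple $\lambda$ with entries in $I$, zeros also being allowed in (C) and (O).

For $p\in I$, let $m_p$ be the multiplicity of $p$ in $\lambda$. By convention $m_{p_0-1}=0$. Put
$$\ell=\sum_{p\in I}m_p,\qquad z=N-2\ell,\qquad \Sigma_i\lambda=\lambda_1+\dots+\lambda_i,\qquad|\lambda|=\Sigma_n\lambda .$$
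Write $\mu\preceq\lambda$ if $\Sigma_i\mu\le\Sigma_i\lambda$ for all $i$. This implies $\mu\le_{\rm lex}\lambda$ and $\|\mu\|\le\|\lambda\|$.

The shape of a weight is the decreasing list of the absolute values of its coordinates. Let $\lambda(\omega)$ be the shape of $\gamma(\omega)$. In (O), apply $\gamma$ to any constituent of the restriction of $\omega$ to $SO(U)$.

For even $N>0$, let $\theta$ be conjugation by a reflection. It commutes with $\gamma$ and negates the last coordinate. Call two pairs *associate* if they are equal, differ by $\otimes\det$ in (O), or differ by $\theta$ in (S). Clifford theory gives:

**(2.1)** *The map $\omega\mapsto\lambda(\omega)$ is a bijection from associate classes to shapes. In (O), $\omega\cong\omega\otimes\det$ if and only if $\lambda(\omega)$ has $z=0$.*

### 2.2 Words

Write $U=\bigoplus_kR_k\otimes S_k$, where $S_k$ is the $k$-dimensional irreducible $\mathfrak{sl}_2$-module. The centralizer of the triple in the isometry group is
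$$\prod_{k\text{ good}}O(R_k)\times\prod_{k\text{ bad}}Sp(R_k).$$
Take a highest weight of $V$, and let $a_1\ge a_2\ge\cdots$ be the absolute values of its coordinates on the $k$-th factor.

- For bad $k$, write a *double letter* $[k,a_i]$ for every $i$.
- For good $k$, write a double letter $[k,a_i]$ for each nonzero $a_i$. If there are $r$ of these, also write $\dim R_k-2r$ copies of a *single letter* $\langle k,\sigma\rangle$.

In (C) and (O), $\sigma=+1$ or $-1$ according as $O(\dim R_k-2r)$ acts on the highest weight vector trivially or by $\det$. In (S), single letters carry no sign. There $a_i\in\frac k2+\mathbb Z$, so each $k$ gives at most one single letter.

Give $[k,a]$ the *key* $(k,a)$, and $\langle k,\sigma\rangle$ the key $(k,0)$. The *word* of $\omega$ lists its letters in increasing lexicographic order of keys.

We use the following standard fact about a possibly disconnected reductive group $Z$, with maximal torus and Borel subgroup $T_Z\subset B_Z$.

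**(HW)** *If $\nu$ is a highest weight of an irreducible module $V$, then the highest vectors of weight $\nu$ form an irreducible module for the stabilizer of $(T_Z,B_Z,\nu)$. This module determines $V$.*

**Lemma 1.** *In (C) and (O), the word determines the pair. In (O), tensoring by $\det$ reverses all signs. In (S), two pairs have the same word exactly when they are associate.*

*Proof.* The first two assertions follow from the usual classification for $Sp$ and $O$.

In (S), the word determines the data $(e,h,f,T_Z,B_Z,\nu)$ up to $O(U)$-conjugacy. All coordinates of $\nu$ on orthogonal factors are nonzero. So the stabilizer of the data in $O(U)$ is a torus times $\{\pm1\}^s$, where $s\equiv N \pmod 2$ is the number of single letters.

If $s=0$, there are at most two $SO(U)$-classes of data, each giving one genuine pair. If $s>0$, there is one class. The $s$ generators negate mutually orthogonal odd-dimensional subspaces, so their lifts anticommute. By (HW), the pairs with this word inject into the simple modules of the even Clifford algebra on $s$ generators.

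Thus a word belongs to at most one pair for odd $N$, and to at most two for even $N$. For even $N>0$, $\theta$ preserves words. It acts freely on genuine weights, hence on genuine pairs. ∎

### 2.3 Insertion

Start with $N=0$ and the empty shape. Keep an auxiliary number $\tau$, initially $1$ in (C) and $0$ in (O), and unused in (S). Read the word from left to right. Primes denote the data before the current letter.

**Double letter $[k,a]$.** Put $N=N'+2k$ and
$$b=a+N-\delta-\bar k,\qquad B(p)=pk+m'_{p-1}+2\sum_{i\ge p}m'_i .$$
Take the largest $p\in I$ with $B(p)\le b$. Add $2$ to each entry of $\lambda'$ that is $\ge p$. Then insert $k$ new entries from $\{p,p+1\}$ so that $|\lambda|=|\lambda'|+b$. Put $\tau=(-1)^{k-\bar k}\tau'$.

**Single letter $\langle k,\sigma\rangle$.** Put $N=N'+k$, and add $1$ to each nonzero entry of $\lambda'$.

- In (S), pad with entries $\frac12$ to length $n$.
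- In (C) and (O), let $\epsilon=0$ if $\sigma=\tau'$, and $\epsilon=1$ otherwise. Follow the nonzero entries by $z'-\delta+\epsilon$ ones, and pad with zeros to length $n$. Put $\tau=\sigma$.

Let $\Gamma(\omega)$ be the final shape.

**Theorem A.** *In all three cases, $\lambda(\omega)=\Gamma(\omega)$. The inverse map is given by the deletion rule of §2.4.*

*This determines $\gamma$ except for the sign of a nonzero last coordinate in type D. That sign is as follows.*

1. *For a genuine pair of $Spin_{2n}$, it is the unique sign giving the central character of $V$.*
2. *For a pair of $SO_{2n}$, all letters are double. From each pair of opposite weights of $T_Z$ on $U$, choose one as a coordinate, so that a highest weight of $V$ has nonnegative coordinates. Let $X\subset U$ be the sum of the chosen weight spaces. The sign is positive exactly when $X$ is $SO_{2n}$-conjugate to the standard maximal isotropic subspace.*

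**Example.** Take Jordan type $(4,3,3,2,2,1,1)$ in $Sp_{16}$, with word $[1,1]\,[2,3]\,[3,2]\,\langle4,-1\rangle$. Insertion gives
$$(3)\to(5,3,2)\to(7,5,4,2,2,2)\to(8,6,5,3,3,3,1,0).$$

### 2.4 Deletion

For a shape $\lambda$, put $w_p=m_p+m_{p+1}$ for $p\in I$, and
$$w_0=z-\delta+m_1\ \text{ in (C), (O)},\qquad w_0=2z+2m_{1/2}-1\ \text{ in (S)}.$$
Let $k=k(\lambda)$ be the least integer with $\bar k\ge w_0$ and $k\ge w_p$ for all $p\in I$. If $N>0$ and $w_p=k$ for some $p\in I$, take the largest such $p$ and put
$$a(\lambda)=pk+m_{p+1}+2\sum_{i\ge p+2}m_i-(N-\delta-\bar k).$$
Otherwise put $a(\lambda)=0$.

- If $k$ is bad or $a(\lambda)>0$, record $[k,a(\lambda)]$. Delete the entries $p$ and $p+1$, subtract $2$ from the larger entries, and lower $N$ by $2k$.
- Otherwise record a single letter of length $k$, with $\epsilon=k-w_0$. Delete the entries $\le1$, subtract $1$ from the rest, lower $N$ by $k$, and pad with zeros.

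Repeat until $N=0$. Recover the signs from left to right by $\sigma=(-1)^\epsilon\tau'$. In (O) the first sign is arbitrary.

**Lemma 2.** *Insertion is well defined. Its output $\lambda$ has $(k(\lambda),a(\lambda))$ equal to the key of the last letter, and deletion undoes the last step. In (C), $\tau=(-1)^\ell$. In (O), $\tau\ne0$ if and only if $z>0$. Consequently $\Gamma$ is an injective function on associate classes.*

*Proof.* Induct on the length of the word. Put $k'=k(\lambda')\le k$, which is $0$ for the empty word.

*Double letter.* We have $B(p+1)-B(p)=k-m'_{p-1}-m'_p\ge0$. Also
$$b-B(p_0)=a+z'+(1-p_0)k+(k-\bar k)-\delta$$
is a nonnegative integer, because $k$ is bad or $a>0$. Hence $p$ exists, and $B(p)\le b<B(p+1)$.

The required number of new entries $p+1$ is $y=b-B(p)+m'_{p-1}$. So $m'_{p-1}\le y<k-m'_p$, and the new multiplicity sequence is
$$(\dots,m'_{p-1},\ k-y,\ y,\ m'_p,\dots).$$
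Thus $z=z'$, $w_p=k$, $w_{p+1}<k$, and $w_i\le k$ for all $i\in I$.

Suppose $w'_i=k$ for some $i\ge p$, and take the largest such $i$. Then $k'=k$, and
$$B(i+2)=a(\lambda')+N-\delta-\bar k\le b.$$
This contradicts the choice of $p$. So $p$ is the largest index with $w_p=k$.

If $p>p_0$, then $w_0=w_0'\le\bar k$. If $p=p_0$, substitution gives $w_0=\bar k-a$ in (C) and (O), and $w_0=2\bar k-k-2a+1$ in (S). Both are at most $\bar k$. Hence $(k(\lambda),a(\lambda))=(k,a)$. The claims about $\tau$ persist, since $\ell=\ell'+k$.

*Single letter, (C) or (O).* We have $m_1=z'-\delta+\epsilon\ge0$, because in (O) the condition $z'=0$ forces $\epsilon=1$. Directly,
$$z-\delta=k-(z'-\delta)-2\epsilon,\qquad (w_0,w_1,w_2,\dots)=(k-\epsilon,\ w'_0+\epsilon,\ w'_1,\dots).$$

If $k'<k$, then $z'-\delta\le w_0'\le k-2$. So $z\ge\delta$, $k(\lambda)=k$, and $w_p<k$ for $p\ge1$.

If $k'=k$, the previous letter equals the present one, so $\epsilon=0$. Again $z\ge\delta$ and $k(\lambda)=k$. For good $k$, the formula for $a(\lambda)$ can be rewritten as $\sum_{i=0}^{p-1}(k-w_i)$. Hence $a(\lambda)=a(\lambda')=0$.

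In (C), $z'$ is even, so $(-1)^\ell=(-1)^\epsilon\tau'=\sigma$.

*Single letter, (S).* Here $k'<k$ and $z+z'=1$. We get $w_0=k$, $w_{1/2}=(k+w_0')/2<k$, and $w_{p+1}=w'_p<k$ for $p\in I$.

In each case deletion recovers the last step. The final assertion follows from Lemma 1. ∎

## 3. Interpolation polynomials

In this section $G$ is connected reductive or one of the groups of §2. Fix a real number $0<q<1$, and let $c\in\mathbb C^*$ act on $\mathfrak g$ by $c^{-2}$.

An equivariant bounded coherent complex $\mathcal F$ on $\mathfrak g$ has a class in $K^{G\times\mathbb C^*}(\mathfrak g)=R(G\times\mathbb C^*)$. Let $\operatorname{ch}\mathcal F(g)$ be the value of this class at $(g,q)$. It equals the trace of $(g,q)$ on the derived fibre at any fixed point.

For $s\in Z_e$, the element $(sq^h,q)$ fixes $e$. Put
$$E_e(s)=\det(1-q^2sq^h\mid\mathfrak g^e).$$
This function has no zeros on a maximal compact subgroup of $Z_e$, so it can be cancelled from identities of regular functions on $Z_e$.

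We use three published results.

**(P1)** [AB, B1] Equivariant perverse coherent sheaves on the nilpotent cone form the finite-length heart of a bounded $t$-structure. The simple objects are the intermediate extensions of irreducible equivariant bundles on orbits. For $G\times\mathbb C^*$ these are objects $IC_\omega$, $\omega\in\Omega(G)$, and their twists by characters of $\mathbb C^*$. Restriction to $G^\circ$ is exact and commutes with intermediate extension.

**(P2)** [B1] Let $G$ be connected and $\lambda\in\Lambda^+$. Let $A_\lambda$ be the derived pushforward of $\mathcal O(\lambda)$ from the Springer resolution. Up to a fixed shift, it is perverse. Its $G$-equivariant composition factors are $IC_{\gamma^{-1}(\lambda)}$, once, and objects $IC_{\gamma^{-1}(\mu)}$ with $\mu<\lambda$ in the root order.

**(P3)** [M, §10] For dominant $\lambda$ and positive $W$-invariant parameters $t_\alpha$, the Hall–Littlewood sum
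$$\sum_{w\in W}w\Big(x^\lambda\prod_{\alpha>0}\frac{1-t_\alpha x^{-\alpha}}{1-x^{-\alpha}}\Big)$$
is a nonzero multiple of the orbit sum of $x^\lambda$, plus lower orbit sums.

Let $P_\omega=\operatorname{ch}IC_\omega$, normalized by a sign and a power of $q$ as in (a) below. It is a real linear combination of characters of $G$.

**Proposition 3.** *Let $\omega=(e,V)$.*

*(a) $P_\omega$ transforms under the centre by the central character of $V$. For $s\in Z_e$,*
$$P_\omega(sq^h)=\chi_V(s)E_e(s).$$
*If $e'\notin\overline{Ge}$, then $P_\omega(s'q^{h'})=0$ for all $s'\in Z_{e'}$.*

*(b) If $\mathcal F$ is supported on a closed union $Y$ of nilpotent orbits, then $\operatorname{ch}\mathcal F$ is a combination of the $P_\omega$ with orbit in $Y$.*

*(c) If $G$ is connected, $P_\omega$ is a nonzero multiple of the orbit sum of $x^{\gamma(\omega)}$, plus lower orbit sums. In particular the $P_\omega$ form a basis of $\mathbb C[T]^W$.*

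*Proof.* The centre acts by scalars on a simple object. The complex $IC_\omega$ is supported on $\overline{Ge}$. Near $e$ it is a shifted vector bundle on the smooth orbit, whose conormal space is $\mathfrak g^e$. The Koszul resolution gives (a). Dévissage gives (b).

For (c), the Koszul resolution of the Springer variety in $G/B\times\mathfrak g$ and the Lefschetz fixed point formula show that $\operatorname{ch}A_\lambda$ is $(1-q^2)^{\dim T}$ times the sum in (P3), with $t_\alpha=q^2$.

A $G\times\mathbb C^*$-equivariant composition series of $A_\lambda$ is also a $G$-equivariant one. So $\operatorname{ch}A_\lambda$ is $\pm q^mP_{\gamma^{-1}(\lambda)}$ plus a combination of the $P_{\gamma^{-1}(\mu)}$ with $\mu<\lambda$. Now induct on $\lambda$. ∎

Part (a) has the following consequence.

**(3.1)** *Let $F=\sum u_\omega P_\omega$. If $e$ is not in the boundary of any orbit that occurs, then*
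$$F(sq^h)=E_e(s)\sum_Vu_{(e,V)}\chi_V(s),$$
*and this determines the $u_{(e,V)}$. In particular, if $F$ vanishes at all $sq^h$ with $e$ outside a closed invariant set $Y$, then only orbits in $Y$ occur.*

Return to the three cases, and let $T^+=T$. In (O), let $T^-$ be the family of elements with eigenvalues
$$x_1^{\pm1},\dots,x_n^{\pm1},-1\quad(N\text{ odd}),\qquad x_1^{\pm1},\dots,x_{n-1}^{\pm1},1,-1\quad(N\text{ even}).$$
Write $F^\pm$ for the restriction of a class function to $T^\pm$, padding exponents with a zero when necessary. In (C) and (O), these Laurent polynomials are invariant under signed permutations and determine $F$. Outside (O), only the sign $+$ is used.

**Lemma 4.** *(a) Every exponent of $P_\omega^\pm$ has shape $\preceq\lambda(\omega)$. In (C) and (O), let $c_\omega^\pm$ be the coefficient of $x^{\lambda(\omega)}$. Then $c^+_\omega\neq0$. In (O), $c_\omega^-\ne0$ if $\lambda(\omega)$ has $z>0$, and $P^-_\omega=0$ otherwise.*

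*(b) Let $F$ be a combination of $P$'s in which $P_\omega$ has coefficient $u\ne0$. In (O), assume that no other associate of $\omega$ occurs. Then $F^+$ has an exponent of shape $\succeq\lambda(\omega)$.*

*(c) In (C) and (O), suppose in addition that no exponent of $F^\pm$ is lexicographically greater than $\lambda(\omega)$. Then the coefficient of $x^{\lambda(\omega)}$ in $F^\pm$ is $uc_\omega^\pm$.*

*Proof.* For dominant weights, $\mu<\lambda$ implies strict inequality of their shapes under $\preceq$. So Proposition 3(c) proves (a) on $T^+$. For odd $N$, multiplication by $-1$ proves it on $T^-$. If $z=0$, then $P_\omega=\det\cdot P_\omega$, so $P^-_\omega=0$.

Now let $N$ be even and $\lambda_n=0$. The flag variety consists of isotropic flags of dimensions $1,\dots,n-1$, and $A_\lambda$ is $O(U)$-equivariant. The flags fixed by a generic element of $T^-$ are indexed by the signed permutations of $n-1$ letters.

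On $T^-$, the Lefschetz formula therefore gives $(1-q^2)^{n-1}(1+q^2)$ times the sum in (P3) for type $C_{n-1}$, with $t_\alpha=q^2$ on short roots and $q^4$ on long roots. The composition series argument above then proves (a).

Parts (b) and (c) follow from triangularity. In (O), first combine associate terms using $P_{\omega\otimes\det}^\pm=\pm P_\omega^\pm$. For (b), take a maximal surviving leading exponent above that of $P_\omega$. For (c), take the lexicographically greatest surviving leading exponent. Neither can cancel. ∎

## 4. Removing the last letter

Let the last letter of $\omega=(e,V)$ have key $(k,a)$, and put $Q=q^{k+1}$. Split $U=U_1\perp U'$ compatibly with the triple, so that $e=e_1+e'$. Here $U_1=R\otimes S_k$, with $\dim R=2$ for a double letter and $\dim R=1$ for a single letter. Let $G'$ be the group of the same kind attached to $U'$.

For a double letter, let $x\in\mathbb C^*$ act on $R$ with eigenvalues $x^{\pm1}$. Choose $R$ and $x$ so that a highest weight of $V$ has $x$-coordinate $a$. In (S), pass to the double cover with coordinate $x^{1/2}$. For a single letter, put $x=1$. Define
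$$\Phi(x,g')=E_{e_1}(x)\det(1-Q\,x\otimes g'\mid R\otimes U'),$$
where $E_{e_1}$ is computed in the isometry algebra $\mathfrak g_1$ of $U_1$.

For $j\le k$, the highest weights of $S_k\otimes S_j$ are $k-1+i$, with $i$ a weight of $S_j$. Therefore
$$E_e(xs')=\Phi(x,s'q^{h'})E_{e'}(s')\qquad(s'\in Z_{e'}).\tag{4.1}$$

**Lemma 5.** *There is a Laurent polynomial $F$ in $x$, whose coefficients are class functions on $G'$, such that*
$$P_\omega(xq^{h_1}g')=\Phi(x,g')F(x,g').\tag{4.2}$$
*Let $F'$ be the coefficient of $x^a$ in $F$. Then $F'$ contains $P_{\omega'}$ with nonzero coefficient, for some $\omega'$ whose word is that of $\omega$ without its last letter. In (C) and (O), $F'$ equals $P_{\omega'}$ plus terms belonging to smaller orbits.*

*Proof.* Consider the Slodowy slice
$$\mathcal S=e_1+\mathfrak g^{f_1}=e_1+(\mathfrak g'\oplus\mathfrak r),\qquad\mathfrak r=\mathfrak g_1^{f_1}\oplus(U_1^{f_1}\otimes U').$$
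We claim that every $X\in\mathcal S$ with $X^k=0$ lies in $e_1+\mathfrak g'$.

Let $X_1:U_1\to U_1$ and $X_2:U_1\to U'$ be the blocks of $X$. The map $X_1-e_1$ does not raise $h_1$-weights, and $X_2$ kills all weight spaces except the highest. For $v$ of lowest weight in $U_1$, this gives
$$0=X^kv=X_1^kv+X_2e_1^{k-1}v .$$
Hence $X_2=0$. The other off-diagonal block vanishes by skew-adjointness.

Now $X_1^k=0$, so $X_1$ lies in the closure of the isometry orbit of $e_1$. The slice in $\mathfrak g_1$ meets that closure only at $e_1$. This proves the claim.

Thus $\mathcal S\cap\overline{Ge}\subset e_1+Y$, where $Y\subset\mathfrak g'$ consists of the nilpotents with Jordan type dominated by that of $e'$.

The derived restriction of $IC_\omega$ to $\mathcal S$ is equivariant for the elements $(xc^{h_1}g',c)$. Its normalized character is the left side of (4.2). By dévissage its class is pushed forward from $e_1+Y$. Pushforward from $e_1+\mathfrak g'$ to $\mathcal S$ multiplies characters by the Koszul factor of $\mathfrak r$, which is $\Phi$. This proves (4.2), and Proposition 3(b) shows that only orbits in $Y$ occur in $F$.

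Setting $g'=s'q^{h'}$ and using (4.1) gives
$$F(x,s'q^{h'})=\chi_V(xs')E_{e'}(s').$$
By (3.1), the coefficient of $P_{(e',V')}$ in $F'$ is the multiplicity of $V'$ in the $x^a$-weight space of $V$. For a single letter this space is all of $V$. For a double letter it is the top weight space.

By highest weight theory, this space has a constituent with the shortened word. In (C) and (O) it is irreducible. ∎

For a double letter, the $x^2$-eigenspace of $\mathfrak g_1$ is $\operatorname{Sym}^2S_k$ in (C), and $\wedge^2S_k$ otherwise. These have $\lceil k/2\rceil$ and $\lfloor k/2\rfloor$ irreducible summands respectively. Hence
$$\deg_xE_{e_1}=2k-\delta-\bar k.\tag{4.3}$$

## 5. A lemma on exterior powers

Put $D_j=\operatorname{diag}(q^{j-1},q^{j-3},\dots,q^{1-j})$. Let $\wedge^j$ denote the character of the $j$-th exterior power of the standard representation.

**Lemma 6.** *Let $k\geq1$ be good, $Q=q^{k+1}$, and $M=k+r$ with $r\ge1$. Let $0\le d<M/2$. Let $\psi$ be a regular class function on $Sp_M$ (if $\delta=0$) or $O_M$ (if $\delta=1$) such that:*

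1. *On each component, $\psi$ is a real combination of $\wedge^0,\dots,\wedge^d$. On the component $\det=\pm1$, the coefficient $c^\pm$ of $\wedge^d$ is nonzero.*
2. *$\psi$ is even or odd under $g\mapsto-g$.*
3. *If $r\ge2$, then $\psi(D_{k+2}\oplus g)=0$ for all $g$.*
4. *$\psi(D_k\oplus g)=\alpha^\pm\det(1-Qg)$ for $\det g=\pm1$, with $\alpha^\pm\neq0$.*

*Then $d\ge r-\delta$. In the orthogonal case, if $d=r-1$, or if $M$ is even and $d=r$, then*
$$\operatorname{sgn}(c^-/c^+)=(-1)^M\operatorname{sgn}(\alpha^-/\alpha^+).$$

*Proof.* Since $\wedge^{M-j}=\det\cdot\wedge^j$, we can write
$$\psi=\sum_{j=0}^M(-1)^jc_j\wedge^j,\qquad c_j=0\ \text{ for }d<j<M-d.$$
In the symplectic case choose $c_j=c_{M-j}$. By (2), the $c_j$ of one parity all vanish.

Define a linear functional on polynomials of degree $\le M$ by $\mathcal L(u^j)=c_j$. Then $\psi(g)=\mathcal L(\det(1-ug))$.

Condition (3) implies that $\mathcal L$ kills all multiples of $\det(1-uD_{k+2})$. Indeed, characteristic polynomials of orthogonal matrices span all polynomials up to the relevant degree. Those of symplectic matrices span the palindromic ones, and in that case $\mathcal L$ kills antipalindromic polynomials by our choice of the $c_j$.

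So $\mathcal L$ is a real combination of evaluations at $q^{k+1},q^{k-1},\dots,q^{-k-1}$. That is,
$$c_j=\phi(j),\qquad\phi(v)=\sum_{i=0}^{k+1}A_iq^{(k+1-2i)v}.$$
By Rolle's theorem, a nonzero function of this form has at most $k+1$ real zeros, counted with multiplicity.

The functions $\phi_\pm(v)=\phi(v)\pm(-1)^M\phi(M-v)$ have the same form. Their zeros are symmetric about $M/2$, and $c^\pm=(-1)^d\phi_\pm(d)$.

In (4), only the evaluations at $Q^{\pm1}$ contribute. For an isometry $g$ in dimension $M$, we have $\det(1-Q^{-1}g)=(-Q)^{-M}\det g\,\det(1-Qg)$. Therefore
$$\alpha^\pm=\det(1-QD_k)\big(A_0\pm(-Q)^{-M}A_{k+1}\big).\tag{5.1}$$
The first factor is positive. The second is the coefficient of $Q^v$ in $\phi_\pm$. So $\alpha^\pm$ has the sign of $\phi_\pm$ near $-\infty$.

*Suppose $M$ is even.* Then $c_j=0$ unless $j\equiv d \pmod 2$. So $\phi_\pm$ vanishes at $M/2$, and at all integers in $[0,M/2)$ other than $d,d-2,\dots$. There are $t=M/2-\lfloor d/2\rfloor-1$ such integers.

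The function $\phi_+$ is even about $M/2$, so its zero there is at least double. Hence $2t+2\le k+1$, which says $2\lfloor d/2\rfloor\ge r-1$. Since $r-\delta$ is even, $d\ge r-\delta$.

In the orthogonal case with $d\in\{r-1,r\}$, we have $2t+2=k+1$. Any further zero of $\phi_\pm$ to the left of $M/2$ would give at least $2t+3$ zeros. So $\phi_+$ and $\phi_-$ have the same zeros there, all simple. Their ratio therefore has the same sign at $d$ as near $-\infty$, as required.

*Suppose $M$ is odd.* The group is orthogonal and $r$ is even. Multiplying $\psi$ by $\det$ negates both $c^-$ and $\alpha^-$, so we may assume that $c_j=0$ for odd $j$.

Then at most $d+1$ of the $c_j$ are nonzero, so $\phi$ has at least $M-d$ zeros. Thus $d\ge r-1$.

Let $d=r-1$, which is odd. These $k+1$ zeros are then all the zeros of $\phi$, and they are simple. We may assume $c_0>0$. Since $k+1$ is even, $\phi$ is positive near both $\pm\infty$. So $A_0,A_{k+1}\ge0$, and (5.1) gives $\alpha^->0$.

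At $0,2,\dots,d-1$, the function $\phi_+$ takes the values $c_0,c_2,\dots,c_{d-1}$, which alternate in sign. So it has at least $(d-1)/2$ zeros in $(0,d-1)$, and as many in the mirror interval. It also vanishes at $M/2$, and at the $M-2d-1$ integers strictly between $d$ and $M-d$. This makes $k$ zeros.

A zero in $(-\infty,0]$ would add two more, which is impossible. Hence $\alpha^+>0$. Finally, $c_d=0$ gives $c^-=-c^+$. ∎

## 6. Proof of Theorem A

In (O), when $\lambda(\omega)$ has $z>0$, put $\kappa(\omega)=\operatorname{sgn}(c_\omega^-/c_\omega^+)$. We prove by induction on $N$ that $\lambda(\omega)=\Gamma(\omega)$, and that
$$\kappa(\omega)=(-1)^\ell\tau\qquad\text{in (O) when }z>0.\tag{6.1}$$
The case $N=0$ is trivial. For the inductive step it suffices to prove the following.

**Claim.** *For every $\omega$, we have $\lambda(\omega)\ge_{\rm lex}\Gamma(\omega)$. If equality holds, so does (6.1).*

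Indeed, by (2.1) and Lemma 2, the map $\lambda(\omega)\mapsto\Gamma(\omega)$ is an injection from the set of shapes to itself. This set is well ordered lexicographically. An injection that never increases its argument is the identity, as one sees by considering the least element it moves.

Take $\omega'$ from Lemma 5. Write $\lambda=\lambda(\omega)$, $\Gamma=\Gamma(\omega)$ and $\lambda'=\lambda(\omega')=\Gamma(\omega')$. Use coordinates $y_i$ on the tori of $G'$.

### 6.1 Double letter

Each pair of eigenvalues $y_i^{\pm1}$ of $g'$ contributes to $\Phi$ the factor
$$\prod_{\pm,\pm}(1-Qx^{\pm1}y_i^{\pm1}).$$
Its Newton polygon has vertices $x^{\pm2}$ and $y_i^{\pm2}$, each with coefficient $Q^2$. Each remaining eigenvalue $\eta=\pm1$ contributes $(1-\eta Qx)(1-\eta Q/x)$.

By Lemma 4(b), after a signed permutation of the $y_i$, the polynomial $F^+$ contains a monomial $x^ay^\nu$ with $\nu$ a shape and $\nu\succeq\lambda'$.

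Compare degrees in (4.2) for two gradings. In the first, $y_1,\dots,y_i$ have degree $1$ and the other variables have degree $0$. In the second, $x$ also has degree $1$. By (4.3), $\Phi$ has degrees $2i$ and $b-a$ respectively. Lemma 4(a) gives
$$\Sigma_i\lambda\ge2i+\Sigma_i\lambda',\qquad\Sigma_{i+k}\lambda\ge b+\Sigma_i\lambda'\qquad(0\le i\le n').$$

Let $j$ be the number of entries raised during insertion. Then $\Sigma_i\lambda\ge\Sigma_i\Gamma$ for $i\le j$ and for $i\ge j+k$.

Suppose the first difference between $\lambda$ and $\Gamma$ is $\lambda_i<\Gamma_i$. Then $j<i<j+k$. So $\lambda_l\le p\le\Gamma_l$ for $i\le l\le j+k$, which contradicts $\Sigma_{j+k}\lambda\ge\Sigma_{j+k}\Gamma$. Thus $\lambda\ge_{\rm lex}\Gamma$.

Now assume case (O), $\lambda=\Gamma$, and $z=z'>0$. Order monomials lexicographically with
$$y_1>\dots>y_j>x>y_{j+1}>\cdots.$$
On $T'^\pm$, the left side of (4.2) is obtained from $P_\omega^\pm$ by substituting $xq^{k-1},\dots,xq^{1-k}$ in positions $j+1,\dots,j+k$.

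By Lemma 4(a), no exponent has a larger image than $\Gamma$. An exponent with the same image agrees with $\Gamma$ outside these positions, and has the same sum on them. Its norm is at most $\|\Gamma\|$. Since the entries of $\Gamma$ in these positions differ by at most $1$, it can only permute them.

So the leading coefficient of the left side is a positive multiple of $c_\omega^\pm$.

The leading monomial of $\Phi$ is $y_1^2\cdots y_j^2x^{b-a-2j}$. Its coefficients on $T'^+$ and $T'^-$ have opposite signs, because of the factors $-\eta Q$. Hence $F^\pm$ has leading monomial $x^ay^{\lambda'}$. By Lemma 4(c), applied to $F'$, its coefficient is $c_{\omega'}^\pm$.

Thus $\kappa(\omega)=-\kappa(\omega')$. The right side of (6.1) is multiplied by $(-1)^k(-1)^{k-\bar k}=-1$ as well. This proves the Claim for a double letter.

### 6.2 Single letter

Equation (4.2) becomes
$$P_\omega(q^{h_1}g')=C\det(1-Qg')F'(g'),\qquad C>0.\tag{6.2}$$
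On each $T'^\pm$, the lexicographically leading monomial of the determinant is the product of all the variables. So if $F'^\pm$ has leading exponent $\nu$, then $P_\omega^\pm$ has an exponent beginning with $\nu+(1,\dots,1)$.

In (S), Lemma 4(b) lets us arrange $\nu\ge_{\rm lex}\lambda'$ by a signed permutation of the variables. All coordinates of exponents of $P_\omega$ have absolute value at least $\frac12$. Hence $\lambda\ge_{\rm lex}\Gamma$.

In (C) and (O), assume $\lambda\le_{\rm lex}\Gamma$. We must prove equality and (6.1). Put
$$\beta=(\lambda'_1+1,\dots,\lambda'_{\ell'}+1),\qquad\text{so that}\qquad\Gamma=(\beta,1^{z'-\delta+\epsilon},0,\dots).$$

The observation following (6.2) shows that $F'^+$ has no exponent lexicographically above $\lambda'$. The same holds for $F'^-$ in (O) when $z'>0$. By Lemma 4(c), their leading terms are $c^\pm_{\omega'}y^{\lambda'}$. Applying the observation again gives
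$$\lambda=(\beta,1^d,0,\dots),\qquad d\le z'-\delta+\epsilon.\tag{6.3}$$

In (C), if $\lambda$ has no zero entry, this already forces $\lambda=\Gamma$. In (O), the single letter implies $\omega\not\cong\omega\otimes\det$, so $\lambda$ has $z>0$ by (2.1). We may therefore assume $d<M/2$, where $M=N-2\ell'=k+z'$.

Suppose $z'>0$. Restrict $P_\omega$ to $(\mathbb C^*)^{\ell'}\times H$, with $H=Sp_M$ or $O_M$, and let $\psi$ be the coefficient of $y^\beta$. We check the hypotheses of Lemma 6, with $r=z'$.

1. By (6.3), the exponents of $\psi^\pm$ have shapes $(1^i,0,\dots)$ with $i\le d$. This gives condition (1), with $c^\pm=c^\pm_\omega$.
2. Condition (2) follows from the central character.
3. Condition (3) follows from Proposition 3(a), since the orbit of type $(k+2,1,\dots,1)$ is not in $\overline{Ge}$.
4. Taking the coefficient of $y^\beta$ in (6.2) gives condition (4), with $\alpha^\pm=C(-Q)^{\ell'}c_{\omega'}^\pm$.

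Therefore
$$z'-\delta\le d\le z'-\delta+\epsilon.\tag{6.4}$$
This also holds, trivially, when $z'=0$.

Let $\zeta$ be $(-1)^{|\lambda|}$ times the scalar by which $-1$ acts on $V$, and define $\zeta'$ likewise. The central character of $P_\omega$ shows that $\zeta=1$ for even $N$, and $\zeta=\kappa(\omega)$ for odd $N$.

The scalars for $V$ and $V'$ differ by $\sigma$, and $|\lambda|=|\lambda'|+\ell'+d$. Hence
$$\zeta\zeta'=\sigma(-1)^{\ell'+d}.\tag{6.5}$$

*Let $N$ be even.* Then $\zeta=1$. Also $\zeta'=(-1)^{\ell'}\tau'$, by Lemma 2 in (C) and by induction in (O). So (6.5) gives $(-1)^d=\sigma\tau'=(-1)^\epsilon$. Since $z'-\delta$ is even, (6.4) forces $\lambda=\Gamma$.

In (O), Lemma 6 now gives
$$\kappa(\omega)=\kappa(\omega')=\zeta'=(-1)^\ell\sigma,$$
which is (6.1).

*Let $N$ be odd.* Then $\zeta'=1$, so $\kappa(\omega)=\sigma(-1)^{\ell'+d}$. This is (6.1) once we know $\lambda=\Gamma$.

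By (6.4), the only other possibility is $\epsilon=1$ and $d=z'-1$. In that case $z'>0$ and $d$ is odd. Lemma 6 and induction give
$$-\sigma(-1)^{\ell'}=\kappa(\omega)=-\kappa(\omega')=-(-1)^{\ell'}\tau'.$$
So $\sigma=\tau'$, contradicting $\epsilon=1$.

This proves the Claim, and hence $\lambda(\omega)=\Gamma(\omega)$. In particular every shape is an output of insertion, so deletion computes the inverse by Lemma 2.

### 6.3 The last sign in type D

Negating the last coordinate of a genuine weight changes its class modulo the root lattice. Since $\gamma$ preserves central characters, assertion (1) follows.

For (2), we have $z=0$, so all letters are double by Lemma 2. Let $\xi(x)\in Z_e$ act by $x$ on $X$ and by $x^{-1}$ on the opposite weight spaces.

The degree of $\chi_V(\xi(x))$ is at least the sum of the numbers $a$ over all letters. By (4.1) and (4.3), each letter contributes $b-a$ to the degree of $E_e(\xi(x))$. So for the given $SO_{2n}$-pair, $P_\omega(\xi(x)q^h)$ has degree at least $\sum b=|\Gamma|$.

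The dominant conjugate of $\xi$ is $(1,\dots,1,\pm1)$, according to the family of $X$. Proposition 3(c) gives
$$\gamma_1+\dots+\gamma_{n-1}\pm\gamma_n\ \ge\ |\Gamma|=\gamma_1+\dots+\gamma_{n-1}+|\gamma_n|.$$
This is the asserted sign. ∎

## 7. Proof of Theorem B

Write $P^G_\lambda$ and $P^L_\lambda$ for the polynomials with leading weight $\lambda$. Choose a dominant cocharacter $\xi$ with centralizer $L$. For a cocharacter $\eta$, let $\deg_\eta$ be the largest pairing of $\eta$ with an exponent. Put
$$\mu=\lambda-2\rho_{\mathfrak u},\qquad \pi=x^{-2\rho_{\mathfrak u}}P_\lambda^L,\qquad\Psi=\det(1-q^2\operatorname{Ad}\mid\mathfrak g/\mathfrak l).$$

Let $\eta\in W\xi$ with $\eta\ne\xi$. Then $\xi-\eta$ is a nonnegative combination of simple coroots. It involves a coroot outside $L$, because $\|\eta\|=\|\xi\|$ and $\xi$ is orthogonal to the coroots of $L$. So $\langle\mu,\eta\rangle<\langle\mu,\xi\rangle$.

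The exponents of $\pi$ lie in the convex hull of $W_L\mu$. Also, $\deg_\eta\Psi$ is at most the sum of the positive $\eta$-weights on $\mathfrak g$. Therefore
$$\deg_\eta\pi<\langle\mu,\xi\rangle,\qquad\deg_\eta\Psi\le\langle2\rho_{\mathfrak u},\xi\rangle.\tag{7.1}$$

**The orbit.** Let $\mathcal O$ be the orbit of $\gamma_G^{-1}(\lambda)$, and put
$$F=\sum_{w\in W/W_L}w(\pi\Psi).$$
By (7.1), the part of $F$ of top $\xi$-degree is a nonzero multiple of $P_\lambda^L$. So $\lambda$ is a maximal exponent of $F$, and $P^G_\lambda$ occurs in $F$.

Suppose $y\in T$ has the form $sq^{h'}$, with $s\in Z_{e'}$ and $e'\notin\overline{Ge}$. If $\Psi(y)\ne0$, then $y$ has no eigenvalue $q^{\pm2}$ on $\mathfrak g/\mathfrak l$. In that case $e',f',h'\in\mathfrak l$ and $s\in L$, so $\pi(y)=0$ by Proposition 3(a).

Thus $\pi\Psi$ vanishes on this $W$-stable set of points, and so does $F$. By (3.1), $\mathcal O\subset\overline{Ge}$.

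Conversely, let $H$ be the part of $P_\lambda^G$ of top $\xi$-degree. It is a class function on $L$ in which $P_\lambda^L$ occurs.

For a triple in $\mathfrak l$ with $e'\notin\overline{\mathcal O}$, and $s\in Z_{e'}\cap L$, we have $P_\lambda^G(\xi(x)sq^{h'})=0$ for all $x$. Hence $H(sq^{h'})=0$. By (3.1), only $L$-orbits in $\overline{\mathcal O}$ occur in $H$. So $e\in\overline{\mathcal O}$, and $\mathcal O=Ge$.

**The representation.** Write $\gamma_G^{-1}(\lambda)=(e,V)$ and $V_0=V_L\otimes\det(\mathfrak u^e)^{-1}$.

Since $[\mathfrak g,e]\cap\mathfrak l=[\mathfrak l,e]$, the orbit $Le$ is open in $Ge\cap\mathfrak l$. It is therefore maximal among the orbits occurring in $H$. By (3.1), $H(sq^h)/E_e^L(s)$ is a combination of irreducible characters of $Z_e\cap L$ that involves $\chi_{V_L}$. In particular it is nonzero.

So $H(sq^h)$ is the top coefficient, in $x$, of $\chi_V(\xi(x)s)E_e(\xi(x)s)$. Up to a nonzero constant, that coefficient is
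$$\chi_{V^{\rm top}}(s)\det(s\mid\mathfrak u^e)E_e^L(s),$$
where $V^{\rm top}$ is the top $\xi$-weight space of $V$. Hence $V_0\subset V^{\rm top}$, and this space is killed by $\mathfrak u\cap\mathfrak z_e$.

**Uniqueness.** Choose $T_Z\subset B_Z\subset Z_e$ with $\xi$ a dominant cocharacter of $T_Z$. After conjugating in $L$, assume $T_Z\subset T$ and $h\in\mathfrak t$. Let $\nu$ be a highest weight of $V_0$, and let $\chi$ be the weight of $\det(\mathfrak u/\mathfrak u^e)$.

On $T_Z$, the function $\pi(sq^h)$ is a nonzero multiple of $\chi_{V_0}(s)s^{-\chi}E^L_e(s)$.

Let $\eta\ne\xi$ be conjugate to $\xi$ under $N_{Z_e}(T_Z)$. Since $\mathfrak u/\mathfrak u^e$ is the positive $\xi$-part of the $Z_e$-module $\mathfrak g/\mathfrak g^e$, we have $\langle\chi,\eta\rangle\le\langle\chi,\xi\rangle$. Using $\deg_\eta E_e^L\ge0$ and (7.1), we obtain
$$\langle\nu,\eta\rangle\le\deg_\eta\pi+\langle\chi,\eta\rangle<\langle\mu,\xi\rangle+\langle\chi,\xi\rangle=\langle\nu,\xi\rangle .$$

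So the stabilizer of $(T_Z,B_Z,\nu)$ fixes $\xi$, and therefore lies in $L$. For any irreducible $V$ as in the theorem, the $\nu$-highest vectors of $V_0$ form a nonzero submodule, for this stabilizer, of the $\nu$-highest vectors of $V$. By (HW), this determines $V$. ∎
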